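\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SO}{\mathrm{SO}_0}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Volume gaps for representations of lattices]{Volume gaps for representations of lattices in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free irreducible lattice in a connected semisimple Lie group $G$ with trivial center and no compact factors. We determine when the maximal volume of representations $\Gamma\to G$ is isolated uniformly in $\Gamma$. For $G=\PU(n,1)$, $n\ge2$, a representation that is not discrete and faithful has at most $2/(n+1)$ of the maximal volume, and an exponentially small fraction of it when $n$ is large. For $G=\SO(n,1)$, $n\geq 4$, it falls short of the maximum by at least a positive constant depending only on $n$, but not by any fixed fraction.
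\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected semisimple Lie group with trivial center and no compact factors, and $X$ is its symmetric space, with volume form $\omega$. We let $\Gamma\subset G$ be a torsion-free irreducible lattice and put $M=\Gamma\backslash X$. When $M$ is closed, Goldman \cite{Go} assigned to a representation $\rho\colon\Gamma\to G$ the number $\int_MF^*\omega$, where $F\colon X\to X$ is any smooth $\rho$--equivariant map. Kim and Kim \cite{KK} extended its absolute value to all lattices by setting
\begin{equation}\label{eq:def}
\Vol(\rho)=\inf\{|\langle\rho_b^*\omega_b,\alpha\rangle| : c(\omega_b)=\omega,\ \alpha\in[M]^{\ell^1}_{\rm Lip}\};
\end{equation}
the notation is recalled in Section \ref{sec:2}. Their main theorem states that $\Vol(\rho)\le\Vol(M)$, with equality exactly when $\rho$ is discrete and faithful. (For nonuniform lattices in $\SO(2,1)$, this last condition must be read as in \cite{BIW}.) Other proofs in rank one are found in \cite{Co88,BCG99,FK,BBI13}, and Kim \cite{Kim} showed that the definitions used in rank one agree.

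We ask how far below $\Vol(M)$ the other values lie. The volume takes finitely many values for a fixed uniform lattice \cite{BCG07,DLSW}, and for a fixed nonuniform lattice in $\SO(n,1)$, $n\ge4$ \cite{KK16}. Sequences of representations of a fixed nonuniform lattice whose volumes tend to the maximum are rigid \cite{FS,Sa}. For maps between closed manifolds of dimension greater than four, Connell \cite{Con} obtained an additive gap that depends, among other things, on the injectivity radius. Gaps independent of $\Gamma$ follow from the integrality of characteristic numbers. This applies to uniform lattices in $\PU(n,1)$ and, by Bucher, Burger and Iozzi \cite{BBI21}, to all lattices in $\SO(n,1)$ with $n\geq4$ even. These gaps are additive, so they are negligible in proportion when $\Vol(M)$ is large.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\rho\colon\Gamma\to G$ be a representation that is not discrete and faithful.
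\begin{enumerate}
\item If $G=\PU(n,1)$ with $n\ge2$, then
$$\Vol(\rho)\le\min\Big\{\frac{2}{n+1},\ e^{1-n/1000}\Big\}\Vol(M).$$
\item If $G=\SO(n,1)$ with $n\ge4$, then $\Vol(\rho)\le\Vol(M)-\varepsilon_n$, where $\varepsilon_n>0$ depends only on $n$.
\item If $G$ is not isomorphic to any $\PU(n,1)$ or $\SO(n,1)$, then $\Vol(\rho)=0$.
\end{enumerate}
\end{thm}

To our knowledge, (1) was not known with any factor less than $1$ independent of $\Gamma$, even for uniform lattices, and (2) is new for odd $n$. Part (3) is a routine consequence of superrigidity, essentially contained in \cite{KK} in higher rank. We include it to complete the list. Neither the form nor the range of (2) can be improved.

\begin{thm}\label{thm:sharp}
Let $G=\SO(n,1)$ with $n\geq2$.
\begin{enumerate}
\item There is $v>0$ such that, for all integers $k\ge2j>0$, some uniform lattice with $\Vol(M)=kv$ has a representation with $\Vol(\rho)=(k-2j)v$.
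\item If $n=2$ or $3$, there is a lattice for which the non-maximal values of $\Vol(\rho)$ accumulate at $\Vol(M)$.
\end{enumerate}
\end{thm}

The second statement is well known. Thus a multiplicative gap uniform in $\Gamma$ exists if and only if $X$ is not a real hyperbolic space, and in that case $\Vol(\rho)>\frac23\Vol(M)$ already forces $\rho$ to be discrete and faithful. Since covolumes of lattices in $G$ are bounded below, a uniform additive gap exists if and only if $X\ne\mathbb H^2,\mathbb H^3$.

\begin{cor}\label{cor:maps}
Let $f\colon M\to N$ be a map between closed oriented manifolds covered by $X$, not homotopic to a covering. If $X=\mathbb H^n_{\mathbb C}$ with $n\ge2$, then $\Vol(M)\ge\frac{n+1}2|\deg f|\Vol(N)$. If $X=\mathbb H^n$ with $n\ge4$, then $\Vol(M)\ge|\deg f|\Vol(N)+\varepsilon_n$.
\end{cor}

We do not determine the best constants, and our $\varepsilon_n$ is not effective. The factor in Theorem \ref{thm:main}(1) cannot be replaced by $0$ when $n=2$, because of Mostow's surjections between complex hyperbolic surfaces \cite{To}.

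The proof of (1) starts, as in \cite{Co88,KM}, from an equivariant holomorphic map of the ball. Its Schwarzian derivative is a nonzero holomorphic section of a bundle twisted by the ramification divisor. A Bochner formula, in the spirit of the vanishing theorems of Calabi--Vesentini and Bogomolov, then shows that a certain difference of nef classes is not big. The holomorphic Morse inequality converts this into the factor $2/(n+1)$. The semipositive form $\eta$ used below also appears in Koziarz--Mok \cite{KMok}, and Hu and Zhang \cite{HZ} use related Wronskian sections to count totally geodesic submanifolds. For (2) we use the natural map of Besson, Courtois and Gallot \cite{BCG95,BCG99}. A small volume deficit controls it only on the thick part of $M$. We carry this control across the thin part by means of the global homeomorphism theorem for quasiregular maps.

Section \ref{sec:2} expresses the volume through equivariant maps. Sections \ref{sec:3}, \ref{sec:4} and \ref{sec:5} prove parts (3), (1) and (2) of Theorem \ref{thm:main}. Section \ref{sec:6} proves Theorem \ref{thm:sharp} and Corollary \ref{cor:maps}.

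\section{Preliminaries}\label{sec:2}

\subsection{Volume invariant}
Let $m=\dim X$. Integrating $\omega$ over geodesic simplices gives a continuous $G$--invariant cocycle $V$ on $X^{m+1}$. In \eqref{eq:def}, $\omega_b$ runs over the continuous bounded cohomology classes of $G$ that the comparison map $c$ sends to the class of $V$. Each is represented by a bounded cocycle $V+\delta b$, with $b$ continuous and $G$--invariant. In rank one, geodesic simplices of any fixed dimension at least $2$ have bounded volume \cite{IY}, so $b=0$ is allowed.

The set $[M]^{\ell^1}_{\rm Lip}$ consists of the $\ell^1$--homology classes of locally finite fundamental cycles with summable coefficients and uniformly Lipschitz simplices. If $F\colon X\to X$ is continuous and $\rho$--equivariant, then $\rho_b^*\omega_b$ is represented by the cochain $F^*(V+\delta b)$, evaluated on the vertices of lifted simplices \cite[\S3.2]{KK}. If $\rho(\Gamma)$ lies in a closed amenable subgroup, then $\rho_b^*\omega_b=0$ and hence $\Vol(\rho)=0$.

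\subsection{Equivariant maps}
Write $\Jac_kF=\|\Lambda^kdF\|$ and $\Jac F=\Jac_mF$.

\begin{lemma}\label{lem:integral}
Let $F\colon X\to X$ be smooth and $\rho$--equivariant. Suppose that either
\begin{itemize}
\item[(a)] $F$ is Lipschitz, or
\item[(b)] $G$ has rank one, $m\ge3$, $\Jac_{m-1}F$ is bounded, and $\omega_b=[V]$.
\end{itemize}
Then $\langle\rho_b^*\omega_b,\alpha\rangle=\int_MF^*\omega$ for every $\alpha\in[M]^{\ell^1}_{\rm Lip}$. In particular $\Vol(\rho)\le|\int_MF^*\omega|$.
\end{lemma}

\begin{proof}
Let $z$ be a cycle as above representing $\alpha$. Exhaust $M$ by compact sets $M_T$, and let $z_T$ be the finite sum of the terms of $z$ that meet $M_T$. Then $\partial z_T=-\partial(z-z_T)$ is supported outside $M_T$, and $\|\partial z_T\|_1\to0$. Integration over $z$ and over $M$ agree on compactly supported $m$--forms, hence on bounded ones by dominated convergence. The form $F^*\omega$ is bounded in both cases, so $\int_{z_T}F^*\omega\to\int_MF^*\omega$.

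Let $P$ be the geodesic chain homotopy to the straightening, so that $\partial P+P\partial=\mathrm{str}-\id$. Computing on lifts of simplices, Stokes' theorem gives
$$\langle F^*(V+\delta b),z_T\rangle-\int_{z_T}F^*\omega=b(F\partial z_T)+\int_{PF\partial z_T}\omega .$$
It suffices to show that the right side is $O(\|\partial z_T\|_1)$.

In case (a), the simplices of $F\partial z_T$ are uniformly Lipschitz, and so are their images under $P$ \cite[Proposition 4.1]{KK}. The invariant continuous cochain $b$ is bounded on tuples of bounded diameter. The estimate follows.

In case (b) we have $b=0$, and for large $T$ the cycle $\partial z_T$ is a sum of cycles $y$ lying in the cusps. For $\xi\in\partial X$, contracting $\omega$ with a fixed multiple of the gradient of the Busemann function of $\xi$ gives a bounded primitive $\beta_\xi$ of $\omega$. A cusp group $\Lambda$ is amenable, so $\rho(\Lambda)$ preserves a probability measure on $\partial X$. Averaging the $\beta_\xi$ gives a bounded $\rho(\Lambda)$--invariant primitive $\beta$. For $y$ in this cusp,
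$$\int_{PFy}\omega=\int_{\mathrm{str}\,Fy}\beta-\int_yF^*\beta .$$
The first term is $O(\|y\|_1)$ because geodesic $(m-1)$--simplices have bounded volume. The second is $O(\|y\|_1)$ because $F^*\beta$ is bounded.
\end{proof}

\section{Superrigid groups}\label{sec:3}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We use the superrigidity theorems of Margulis and Corlette in the following form; see \cite[\S16.1]{WM}. There is a finite-index subgroup $\Gamma'$, which we may regard as a subgroup of a finite cover $\widetilde G$ of $G$, on which $\rho(\gamma)\in\hat\rho(\gamma)C$. Here $\hat\rho\colon\widetilde G\to G$ is a continuous homomorphism and $C\subset G$ is a compact subgroup centralizing its image.

If $\hat\rho$ has finite kernel, then it induces an automorphism of $G$ and $C$ is trivial. Then $\rho$ is discrete and faithful, which is excluded. So $\hat\rho$ kills a simple factor of $\widetilde G$.

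Let $K$ be the stabilizer in $\widetilde G$ of a point $x\in X$, and let $x'$ be fixed by the compact group $\hat\rho(K)C$. The map $F(gx)=\hat\rho(g)x'$ is smooth, Lipschitz and $\rho|_{\Gamma'}$--equivariant. It is constant along a factor of $X$, so $F^*\omega=0$. Lifting a fundamental cycle to $\Gamma'\backslash X$ multiplies $\langle\rho_b^*\omega_b,\alpha\rangle$ by the index of $\Gamma'$. By Lemma \ref{lem:integral}(a) the pairing vanishes.
\end{proof}

\section{Complex hyperbolic lattices}\label{sec:4}

Let $G=\PU(n,1)$ with $n\ge2$. We take for $X$ the unit ball of $\mathbb C^n$ with the K\"ahler form $\kappa=-\ddb\log(1-|z|^2)$, so that $\omega$ is a constant multiple of $\kappa^n$. Assume that $\rho$ is not discrete and faithful and that $\Vol(\rho)>0$.

\subsection{The holomorphic map and its Schwarzian}
The group $\rho(\Gamma)$ fixes no point of $\partial X$. By Corlette \cite{Co88} and Koziarz--Maubon \cite[Theorem B and \S2]{KM}, there is then an equivariant harmonic map $f\colon X\to X$ of finite energy, and it is holomorphic or antiholomorphic if its real rank is at least $3$ somewhere. If the rank were at most $2$ everywhere, Lemma \ref{lem:integral}(b) would give $\Vol(\rho)=0$. Composing with complex conjugation if necessary, we may assume that $f$ is holomorphic. Put
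$$h=f^*\kappa,\qquad\eta=\kappa-h .$$
These closed forms descend to $M$, and both are semipositive by the Schwarz lemma. Lemma \ref{lem:integral} gives
\begin{equation}\label{eq:ratio}
0<\frac{\Vol(\rho)}{\Vol(M)}\le\frac{\int_Mh^n}{\int_M\kappa^n}.
\end{equation}

The Jacobian $J=\det df$ is therefore a nonzero holomorphic section of the Hermitian line bundle $L=K_M\otimes f^*K_X^{-1}$, whose curvature form is $(n+1)\eta$. Let $S=\nabla df$. Where $J\neq0$, put $B=(df)^{-1}S$ and
$$\Sigma^k_{ij}=B^k_{ij}-\tfrac1{n+1}\big(\delta^k_iB^p_{pj}+\delta^k_jB^p_{pi}\big).$$
Repeated indices are summed. This tensor is symmetric in $i,j$ and trace-free.

In the coordinates of the ball, the Christoffel symbols are $(\delta^k_i\bar z_j+\delta^k_j\bar z_i)/(1-|z|^2)$. Terms of this shape do not affect $\Sigma$, so we may compute $\Sigma$ with the ordinary second derivatives of $f$ in place of $S$. Thus $\Sigma$ is the classical Schwarzian derivative of $f$ (see \cite{MM}), and
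$$s=J\,\Sigma\in H^0\big(M,\mathrm{Sym}^2T^*M\otimes TM\otimes L\big)$$
is holomorphic on all of $M$. It is bounded, because $df$ and $S$ are bounded by the Cauchy estimates.

The Schwarzian vanishes identically only for restrictions of projective transformations. If $f$ were one, it would conjugate the inclusion of $\Gamma$ to $\rho$ in $\mathrm{PGL}_{n+1}(\mathbb C)$, and $\rho$ would be discrete and faithful. Hence $s\ne0$.

\begin{prop}\label{prop:vanish}
There is no continuous function $\psi\colon M\to[-\infty,\infty)$, bounded above and not identically $-\infty$, such that on $\{\psi>-\infty\}$ the function $\psi$ is smooth and
$$\Theta_\psi:=(n-1)h-2\eta+\ddb\psi>0 ,$$
and such that $\{\psi>-\infty\}$ is dense in $M$.
\end{prop}

\begin{proof}
First let $\psi$ be any smooth function, and multiply the metric of $L$ by $e^\psi$. The curvature of $L$ becomes $\theta=(n+1)\eta-\ddb\psi$, so that $\Theta_\psi=(n-1)\kappa-\theta$. In a unitary frame the curvature of $TM$ is $[\nabla_k,\nabla_{\bar l}]v^p=-(\delta_{kl}v^p+\delta^p_kv^l)$. Hence
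$$[\nabla_k,\nabla_{\bar l}]s^p_{ij}=(\delta_{kl}+\theta_{k\bar l})s^p_{ij}+\delta_{il}s^p_{kj}+\delta_{jl}s^p_{ik}-\delta^p_ks^l_{ij}.$$
Contract $p$ with $k$ and put $E_{ij}=\nabla_ks^k_{ij}$. As $s$ is holomorphic and trace-free, we get $\nabla_{\bar l}E_{ij}=(\Theta_\psi)_{k\bar l}s^k_{ij}$. In the new metric, therefore,
$$\nabla_{\bar l}\big(E_{ij}\overline{s^l_{ij}}\big)=|E|^2+(\Theta_\psi)_{k\bar l}\,s^k_{ij}\overline{s^l_{ij}} .$$
Multiply by $\zeta^2$, where $\zeta$ is a real function with compact support, integrate by parts, and absorb the cross term into $\zeta^2|E|^2$. In terms of the original metric the result is
\begin{equation}\label{eq:bochner}
\int_M\zeta^2e^\psi\,\Theta_\psi(s,s)\le\int_M|\bar\partial\zeta|^2e^\psi|s|^2,
\end{equation}
where $\Theta(s,s)=\Theta_{k\bar l}s^k_{ij}\overline{s^l_{ij}}$.

Now suppose that $\psi$ is as in the statement. Choose a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. Then $\psi_r=\chi(\psi+r)-r$ is smooth, bounded, and equal to $\psi$ on $\{\psi>1-r\}$. On the rest of $M$ we have $e^{\psi_r}\le e^{1-r}$ and
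$$\Theta_{\psi_r}\ge(1-\chi')\big((n-1)h-2\eta\big)\ge-2\kappa .$$
Apply \eqref{eq:bochner} to $\psi_r$. Since $M$ is complete, we can let $\zeta\nearrow1$ with $\sup|d\zeta|\to0$. Since $s$ is bounded and $\Vol(M)<\infty$, this gives
$$\int_{\{\psi>1-r\}}e^\psi\Theta_\psi(s,s)\le2e^{1-r}\int_M|s|^2 .$$
Letting $r\to\infty$, we obtain $s=0$, a contradiction.
\end{proof}

\subsection{The factor $2/(n+1)$}
We use the following facts about real $(1,1)$--classes on a compact K\"ahler $n$--fold. A class is \emph{big} if it contains a K\"ahler current. This is an open condition.
\begin{itemize}
\item[(i)] A closed positive current with zero Lelong numbers has nef class. A big class contains a K\"ahler current that is smooth outside a proper analytic set, along which its potentials have logarithmic poles \cite{De}.
\item[(ii)] If $T$ is a closed positive current in a nef class $a$, its absolutely continuous part satisfies $\int T_{ac}^n\le a^n$ \cite[Theorem 4.1]{Bo}.
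\item[(iii)] If $a,b$ are nef and $a^n>n\,a^{n-1}b$, then $a-b$ is big. This is the Morse inequality of Siu and Trapani, in the form proved by Popovici \cite{Po}.
\end{itemize}

\begin{prop}\label{prop:linear}
We have $\int_Mh^n\le\frac2{n+1}\int_M\kappa^n$.
\end{prop}

\begin{proof}
The inequality and the nonvanishing of $s$ are unaffected by finite covers. So we may assume that $M=\overline M\setminus D$, where $\overline M$ is a smooth projective toroidal compactification and $D$ is a smooth divisor, empty if $M$ is closed \cite{Mok}. Near $D$ one has
$$\kappa=\ddb u,\qquad u=-\log(-\log\|w\|^2),$$
where $w$ is a defining section of $D$ with a smooth Hermitian norm. Extend $u$ smoothly over $M$.

Near $D$ the function $u$ is plurisubharmonic with zero Lelong numbers. Hence $\kappa$ extends by zero to a closed positive current on $\overline M$ with zero Lelong numbers. Since $0\le h,\eta\le\kappa$, the Skoda--El Mir theorem shows that the same is true of $h$ and $\eta$. Their classes $a$ and $b$ are nef by (i), and $\int_Mh^n\le a^n$ by (ii).

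The class $a+b$ contains the form $\kappa_0=\kappa-\ddb u$, which is smooth with compact support in $M$. As $u$ is a Busemann function in each cusp, $du$ is bounded. So $\kappa^n-\kappa_0^n$ is a bounded form with a bounded primitive on a complete manifold of finite volume, and its integral vanishes. Thus $(a+b)^n=\int_M\kappa^n$.

We claim that $(n-1)a-2b$ is not big. Otherwise, for small $\delta>0$, the class $(n-1)a-2b-\delta\{D\}$ contains a K\"ahler current $T$ as in (i). Write
$$T+\delta[D]=(n-1)h-2\eta+\ddb\psi\quad\text{on }\overline M .$$
Near $D$ we have
$$\ddb\big(\psi+(n-1)u\big)=T+\delta[D]+(n+1)\eta\ge\delta[D].$$
Therefore $\psi\le\delta'\log\|w\|-(n-1)u+O(1)$ for some $\delta'>0$, and $\psi$ is bounded above. On $M$ we have $\Theta_\psi=T$. This contradicts Proposition \ref{prop:vanish} and proves the claim.

Applying (iii) to $(n-1)a$ and $2b$ now gives $(n-1)a^n\le2n\,a^{n-1}b$. Mixed products of nef classes are nonnegative, so
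$$\int_M\kappa^n=(a+b)^n\ge a^n+n\,a^{n-1}b\ge\frac{n+1}2\,a^n\ge\frac{n+1}2\int_Mh^n.\qedhere$$
\end{proof}

\subsection{The exponential factor}
Let $\mu_1,\dots,\mu_n\in[0,1]$ be the eigenvalues of $\eta$ with respect to $\kappa$. Put $\sigma=\sum\mu_i$ and $|\eta|^2=\sum\mu_i^2$. The next estimate holds for every holomorphic self-map of the ball. What matters is that its constant does not depend on $n$.

\begin{lemma}\label{lem:schwarz}
At every point, $|S|^2\le972\,\sigma^2$.
\end{lemma}

\begin{proof}
Using automorphisms, assume that the point and its image are $0$, and that $df_0=\mathrm{diag}(1-b_1,\dots,1-b_n)$ with $1\geq b_1\ge\dots\ge b_n\ge0$. Then $S$ is the second derivative of $f$ at $0$, and $\sum b_i\le\sigma$. Put $q(v)=\sum b_i|v_i|^2$.

For a unit vector $v$, the function $\varphi(\zeta)=\langle f(\zeta v),v\rangle/\zeta$ maps the disc to the closed disc, and $\varphi(0)=1-q(v)$. The Schwarz--Pick lemma gives $|\varphi'(0)|\le2q(v)$. By homogeneity,
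\begin{equation}\label{eq:pick}
|\langle S(v,v),v\rangle|\le4|v|\,q(v)\qquad(v\in\mathbb C^n).
\end{equation}

Let $u_1,u_2,u_3$ be unit vectors with $q(u_j)\le c_j$, where $c_j>0$. Put $r_j=c_j^{-1/2}$ and $v=\sum r_j\zeta_ju_j$ with $|\zeta_j|=1$. The Fourier coefficient of $\zeta_1\zeta_2\bar\zeta_3$ in $\langle S(v,v),v\rangle$ is $2r_1r_2r_3\langle S(u_1,u_2),u_3\rangle$. Also $|v|\le r_1+r_2+r_3$, and the mean of $q(v)$ over the $\zeta_j$ is at most $3$. So \eqref{eq:pick} yields
$$|\langle S(u_1,u_2),u_3\rangle|\le6\big(\sqrt{c_1c_2}+\sqrt{c_1c_3}+\sqrt{c_2c_3}\big).$$
By continuity this also holds when some $c_j$ vanish.

Write $S_{ijk}=\langle S(e_i,e_j),e_k\rangle$ and fix $i,j$. Take $u_1=e_i$, $u_2=e_j$, and let $u_3$ range over the unit vectors in the span of the $e_k$ with $k\ge\max(i,j)$. Then $q(u_3)\le\min(b_i,b_j)$, and so
$$\sum_{k\ge\max(i,j)}|S_{ijk}|^2\le18^2\,b_ib_j .$$
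Thus the triples whose largest index is $k$ contribute at most $324\sigma^2$ to $|S|^2$. The same argument applies when the largest index is $i$ or $j$.
\end{proof}

We also need the Hodge index inequality for the K\"ahler forms $\kappa_t=\kappa-t\eta$, $0\le t<1$, which are complete and of finite volume:
\begin{equation}\label{eq:hodge}
\int_M\eta^2\kappa_t^{n-2}\int_M\kappa_t^n\le\Big(\int_M\eta\,\kappa_t^{n-1}\Big)^2 .
\end{equation}
The usual proof applies. The closed $L^2$--form $\eta$ differs from its $L^2$--harmonic part by a limit of differentials of compactly supported forms, so the harmonic part gives the same integrals. It is a real $(1,1)$--form whose trace is an $L^2$--harmonic function, hence constant. For such a form \eqref{eq:hodge} follows from the pointwise Cauchy--Schwarz inequality.

\begin{prop}\label{prop:exp}
We have $\int_Mh^n\le e^{1-n/973}\int_M\kappa^n$.
\end{prop}

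\begin{proof}
Denote averages over $M$ by a bar. We have $\bar\sigma>0$, since otherwise $f$ is an isometry. With $\Delta=\sum\nabla_k\nabla_{\bar k}$, the Chern--Lu formula reads
\begin{align*}
\Delta\tr h&=|S|^2-(n+1)\tr h+(\tr h)^2+\tr(h^2)\\
&=|S|^2-(n+1)\sigma+\sigma^2+|\eta|^2 .
\end{align*}
Both $d\tr h$ and $\Delta\tr h$ are bounded, so the average of $\Delta\tr h$ is zero. Using Lemma \ref{lem:schwarz} and $|\eta|^2\le\sigma$, we get $n\bar\sigma\le973\,\overline{\sigma^2}$.

At $t=0$, inequality \eqref{eq:hodge} says that $\overline{\sigma^2}-\overline{|\eta|^2}\le\frac{n-1}n\bar\sigma^2$. Hence $\overline{\sigma^2}\le\bar\sigma+\bar\sigma^2$. Combining the two estimates gives $\bar\sigma\ge n/973-1$.

Finally let $W(t)=\int_M\kappa_t^n$. Inequality \eqref{eq:hodge} is $WW''\le\frac{n-1}n(W')^2$, so $W^{1/n}$ is concave on $[0,1]$. Since $W'(0)=-\bar\sigma W(0)$, we conclude that
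$$W(1)\le(1-\bar\sigma/n)^nW(0)\le e^{-\bar\sigma}W(0).\qedhere$$
\end{proof}

Theorem \ref{thm:main}(1) follows from \eqref{eq:ratio} and Propositions \ref{prop:linear} and \ref{prop:exp}.

\section{Real hyperbolic lattices}\label{sec:5}

Let $X=\mathbb H^n$ with $n\ge4$. For $x\in X$, let $d_x$ and $\nu_x$ be the visual metric and the visual probability measure on $\partial X$, and let $v_x(\xi)$ be the unit vector at $x$ pointing to $\xi$. For a measurable self-map $\psi$ of $\partial X$, put
$$\|\psi\|_x=\int d_x(\psi\xi,\xi)\,d\nu_x(\xi).$$

\subsection{The natural map}
Call a measurable map $\phi\colon\partial X\to\partial X$ \emph{admissible} if $\phi_*\nu_x$ has no atoms. Its \emph{natural map} $F\colon X\to X$ sends $x$ to the barycenter of $\phi_*\nu_x$. It is the smooth map determined by $\int v_{F(x)}(\phi\xi)\,d\nu_x(\xi)=0$, and the construction commutes with isometries on both sides. The following estimates are essentially those of \cite{BCG95,BCG99}.

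\begin{lemma}\label{lem:natural}
\leavevmode
\begin{enumerate}
\item For admissible $\phi$, we have $\Jac F\le1$, and $\Jac_{n-1}F$ is bounded.
\item Let $\phi_j$ be admissible, with natural maps $F_j$, and let $x\in X$. Then $\Jac F_j(x)\to1$ if and only if there are isometries $g_j$ with $\|g_j^{-1}\phi_j\|_x\to0$. In that case $g_j^{-1}F_j\to\id$ in $C^2$ on compact sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $F(x)=x$, and identify $\partial X$ with the unit sphere of $T_xX$. Put $H=\int\phi\,\phi^T d\nu_x$ and $Q=\int\phi(\xi)\,\xi^Td\nu_x(\xi)$. Differentiating the defining equation gives
$$(I-H)\,dF=(n-1)Q .$$
Bessel's inequality gives $nQQ^T\le H$. Let $h_1\ge\dots\ge h_n$ be the eigenvalues of $H$. Their sum is $1$, and $h_1<1$. It follows that
$$\Jac_kF\le\Big(\frac{n-1}{\sqrt n}\Big)^k\prod_{i\le k}\frac{\sqrt{h_i}}{1-h_i},\qquad\prod_{i\le k}\frac{\sqrt{h_i}}{1-h_i}\le2^{k-1}(1-h_1)^{(k-3)/2},$$
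where the second bound uses $h_i\le\min(1-h_1,\frac12)$ for $i\ge2$. This bounds $\Jac_{n-1}F$. For $k=n$, the right side of the first inequality is at most $1$, with equality only if $H=I/n$ \cite[Appendix B]{BCG95}. This proves (1).

For $k=n$ the product also tends to $0$ as $h_1\to1$. So if $\Jac F_j(x)\to1$, compactness gives $H_j\to I/n$. Then $nQ_j$ has norm at most $1+o(1)$ and $|\det(nQ_j)|\to1$. After composing $\phi_j$ with orthogonal maps, we may assume that $nQ_j\to I$. Now $\int\langle\phi_j\xi,\xi\rangle\,d\nu_x=\tr Q_j\to1$, and so $\|\phi_j\|_x\to0$.

Conversely, suppose that $\|\phi_j\|_x\to0$. The point $F_j(y)$ minimizes a convex function of $z$, the $\nu_y$--average of the Busemann functions of the points $\phi_j\xi$. As functions of $(y,z)$, these averages converge smoothly on compact sets to the one for $\phi=\id$, which has a nondegenerate minimum at $z=y$. By the implicit function theorem, $F_j\to\id$ smoothly on compact sets.
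\end{proof}

\subsection{Crossing the thin part}
We use three facts about quasiconformal maps of the sphere $S^k$, $k\ge3$.
\begin{itemize}
\item[(Q1)] A quasiregular local homeomorphism from a conformally parabolic $k$--manifold to $S^k$ is injective. This is a case of the global homeomorphism theorem of Zorich and Gromov; see \cite{Zo} and \cite[\S1]{HP}. It applies to the complement of a finite set in $S^k$.
\item[(Q2)] A $K$--quasiconformal embedding of the complement of a finite set into $S^k$ extends to a $K$--quasiconformal homeomorphism of $S^k$ \cite[\S17]{Va}.
\item[(Q3)] Let $\Psi_j$ be $K_j$--quasiconformal homeomorphisms of $S^k$ with $K_j\to1$. Then $g_j^{-1}\Psi_j\to\id$ uniformly for suitable M\"obius maps $g_j$. If $\Psi_j\to\id$ on some ball, then $\Psi_j\to\id$ uniformly on $S^k$. This follows from compactness of normalized quasiconformal maps \cite{Va} and Liouville's theorem.
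\end{itemize}

\begin{prop}\label{prop:fill}
For every $\delta>0$ there is $\epsilon=\epsilon(n,\delta)>0$ with the following property. Let $F$ be the natural map of an admissible $\phi$, and let $C\subset X$ be a closed convex set with at most two ideal points. If $\Jac F\ge1-\epsilon$ on $\partial C$, then $\Jac F\ge1-\delta$ on $C$.
\end{prop}

\begin{proof}
Consider a sequence of pairs $(\phi,C)$ for which $\inf_{\partial C}\Jac F\to1$ and each $C$ contains a fixed point $x$. We must show that $\Jac F(x)\to1$. We suppress the index. The symbol $o(1)$ refers to this sequence and is uniform in all points considered.

\emph{Step 1: approximating isometries.} Where $dF_z$ is invertible, let $g_z$ be the isometry with $g_z(z)=F(z)$ whose differential is the orthogonal factor in the polar decomposition of $dF_z$. It depends smoothly on the $1$--jet of $F$. By Lemma \ref{lem:natural}(2) and homogeneity, for $y\in\partial C$ we have
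\begin{equation}\label{eq:close}
\|g_y^{-1}\phi\|_y=o(1),
\end{equation}
and the map $z\mapsto g_y^{-1}g_z$ on $B(y,1)$ is $o(1)$--close in $C^1$ to the constant map with value $\id$.

\emph{Step 2: a quasiconformal map.} Let $\Omega\subset\partial X$ be the complement of the ideal points of $C$, and let $p\colon\Omega\to\partial C$ be the nearest point retraction. We claim that
\begin{equation}\label{eq:retract}
\tanh d(p\xi,p\xi')\le d_{p\xi}(\xi,\xi').
\end{equation}
Put $y=p\xi$ and $y'=p\xi'$, and assume $y\neq y'$. By convexity, the angles $\angle_y(\xi,y')$ and $\angle_{y'}(\xi',y)$ are at least $\pi/2$. By the formula for the angle of parallelism, the second condition gives $\cos\angle_y(\xi',y')\ge\tanh d(y,y')$. The first then gives
$$d_y(\xi,\xi')\ge\tfrac\pi2-\angle_y(\xi',y')\ge\cos\angle_y(\xi',y'),$$
which proves \eqref{eq:retract}.

Let $D_\xi$ be the $d_y$--ball of radius $1/2$ about $\xi$, where $y=p\xi$. By convexity $D_\xi\subset\Omega$. By \eqref{eq:retract}, $p$ maps $D_\xi$ into $B(y,1)$, and it is Lipschitz there for $d_y$ with a universal constant. Define
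$$\Phi\colon\Omega\to\partial X,\qquad\Phi(\theta)=g_{p\theta}(\theta).$$
On $D_\xi$ we have $g_y^{-1}\Phi(\theta)=(g_y^{-1}g_{p\theta})(\theta)$. By Step 1, this map is $o(1)$--close to the identity and $(1+o(1))$--bi-Lipschitz for $d_y$.

Thus $\Phi$ is a local homeomorphism with dilatation $1+o(1)$ on the connected set $\Omega$, and it is quasiregular up to a reflection. Since $n-1\ge3$, (Q1) and (Q2) show that $\Phi$ extends to a $(1+o(1))$--quasiconformal homeomorphism of $\partial X$. By (Q3), $g_y^{-1}\Phi$ and its inverse are $o(1)$--close to the identity for $d_y$ on the whole sphere. Put $\psi=\Phi^{-1}\phi=(g_y^{-1}\Phi)^{-1}(g_y^{-1}\phi)$. Then \eqref{eq:close} gives
\begin{equation}\label{eq:psi}
\|\psi\|_y=o(1)\qquad\text{for all }y\in p(\Omega).
\end{equation}

\emph{Step 3: changing the base point.} Fix $\xi\in\Omega$, and put $y=p\xi$ and $t=d(x,y)$. The conformal factor of $d_x$ with respect to $d_y$ at $\theta$ is
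$$\big(\cosh t-\sinh t\,\cos\angle_y(x,\theta)\big)^{-1}.$$
Since $x\in C$, we have $\angle_y(x,\xi)\ge\pi/2$ when $t>0$. So on $D_\xi$ this factor lies between $e^{-t}$ and $4e^{-t}$.

Let $B_\xi$ be the $d_x$--ball of radius $e^{-t}/4$ about $\xi$. It lies in the $d_y$--ball of radius $1/4$ about $\xi$. For $\theta\in B_\xi$ we have $d_x(\psi\theta,\theta)\le4\pi\,d_y(\psi\theta,\theta)$. Indeed, if $d_y(\psi\theta,\theta)<1/4$, then the shortest arc between the two points stays in $D_\xi$, and otherwise the inequality is trivial. By \eqref{eq:psi},
$$\int_{B_\xi}d_x(\psi\theta,\theta)\,d\nu_x(\theta)\le4\pi(4e^{-t})^{n-1}\|\psi\|_y=o(1)\,\nu_x(B_\xi).$$
By the Besicovitch covering theorem, a subfamily of the balls $B_\xi$ covers $\Omega$ with multiplicity bounded in terms of $n$. Summing gives $\|\psi\|_x=o(1)$.

Finally, (Q3) provides an isometry $g$ such that $g^{-1}\Phi$ is uniformly $o(1)$--close to the identity for $d_x$. Then $\|g^{-1}\phi\|_x=\|(g^{-1}\Phi)\psi\|_x=o(1)$, and Lemma \ref{lem:natural}(2) gives $\Jac F(x)\to1$.
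\end{proof}

\subsection{The additive gap}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\mu$ be a Margulis constant for $X$, and let $v$ be the volume of a ball of radius $\mu/2$. Call $x\in X$ \emph{thin} if $d(x,\gamma x)<\mu$ for some $\gamma\in\Gamma\setminus\{1\}$, and \emph{thick} otherwise. Thick points exist, and the ball of radius $\mu/2$ about a thick point embeds in $M$.

Let $U$ be a component of the thin set, and let $C$ be its closed convex hull. By the Margulis lemma, $U$ is defined by the elements of its stabilizer, which fixes an ideal point $\xi$. Moreover $U$ lies in a horoball or in a bounded neighborhood of a geodesic. So $C$ has at most two ideal points.

Displacement functions of elements fixing $\xi$ do not increase along rays to $\xi$, so $U$ is a union of such rays. Since triangles are thin, a segment with endpoints in $U$ stays within a universal distance of $U$. Every point of the convex hull of $U$ lies in a simplex with $n+1$ vertices in $U$, and such a simplex lies within a distance depending only on $n$ of its edges. Thus $C$ lies in the $R$--neighborhood of $U$ for some $R=R(n)$. As $U$ is open, $\partial C$ is disjoint from $U$. Hence every point of $\partial C$ is within distance $R$ of $\partial U$, which consists of thick points.

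By Lemma \ref{lem:natural}(2), there is $\delta=\delta(n)>0$ such that any natural map satisfies $|dF_x(w)|\ge|w|/2$ for all $w\in T_xX$ whenever $\Jac F(x)\ge1-\delta$. Let $\epsilon\le\delta$ be given by Proposition \ref{prop:fill}. By Lemma \ref{lem:natural}(2) again, there is $\varepsilon_n\in(0,v)$ such that $\Jac F(x)>1-\varepsilon_n/v$ implies $\Jac F\ge1-\epsilon$ on $B(x,R+\mu)$.

Suppose that $\Vol(\rho)>\Vol(M)-\varepsilon_n$. Then $\Vol(\rho)>0$, so $\rho(\Gamma)$ is nonelementary. By \cite[Theorem 0.2]{BM}, there is a measurable $\rho$--equivariant map $\phi\colon\partial X\to\partial X$. If $\phi_*\nu_x$ had an atom, ergodicity of $\Gamma$ on $\partial X\times\partial X$ would make $\phi$ essentially constant, and $\rho(\Gamma)$ would fix a point. So $\phi$ is admissible, and its natural map $F$ is $\rho$--equivariant. Lemmas \ref{lem:integral}(b) and \ref{lem:natural}(1) give
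$$\int_M(1-\Jac F)\le\Vol(M)-\Vol(\rho)<\varepsilon_n ,$$
with a nonnegative integrand.

Every thick point is therefore within $\mu/2$ of a point where $\Jac F>1-\varepsilon_n/v$. Hence $\Jac F\ge1-\epsilon$ at all thick points and on each $\partial C$. By Proposition \ref{prop:fill}, $\Jac F\ge1-\delta$ on all of $X$. So $|dF(w)|\ge|w|/2$ everywhere. As $X$ is complete, $F$ is a covering map, and thus a diffeomorphism of $X$. It conjugates the action of $\Gamma$ to the action by $\rho$, so $\rho$ is discrete and faithful.
\end{proof}

\section{Examples and maps between manifolds}\label{sec:6}

The examples below are folded hyperbolic structures. For surfaces such structures are studied in \cite{GKW}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) By Millson \cite{Mi}, there is a closed oriented hyperbolic $n$--manifold $N$ containing a connected, embedded, two-sided, nonseparating totally geodesic hypersurface. Put $v=\Vol(N)$. The $k$--fold cyclic cover $M$ dual to the hypersurface is a cycle of $k$ copies of $N$ cut open. Let $B$ be the union of $j$ consecutive copies, and let $A$ be the union of the others.

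The preimage of $\partial B$ in $X$ is a locally finite family of disjoint hyperplanes. They cut $X$ into chambers whose adjacency graph is a tree. Define $F$ to be the identity on one chamber over $A$. On the chamber reached from it by crossing the walls $W_1,\dots,W_l$ in turn, put $F=r_1\cdots r_l$, where $r_i$ is the reflection in $W_i$. Then $F$ is Lipschitz. It preserves orientation over $A$ and reverses it over $B$.

A map that is isometric on each chamber and folds along every wall is determined by its restriction to one chamber. So for each $\gamma\in\Gamma=\pi_1(M)$ there is a unique isometry $\rho(\gamma)$ with $F\gamma=\rho(\gamma)F$, and it preserves orientation. This defines a representation $\rho\colon\Gamma\to G$. As $M$ is closed, $\Vol(\rho)$ is the absolute value of Goldman's invariant \cite[Lemma 3.3]{KK}, which can be computed with the Lipschitz map $F$. Hence
$$\Vol(\rho)=\Vol(A)-\Vol(B)=(k-2j)v .$$

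(2) For $n=3$, take a one-cusped manifold $M$. The holonomy of a hyperbolic Dehn filling has the volume of the filled manifold \cite{BBI21,Kim}. By Thurston's theorem these volumes tend to $\Vol(M)$ from below. For $n=2$ and $\Gamma$ nonuniform, $\Vol(\rho)$ is $2\pi$ times the absolute value of the Toledo invariant \cite[Proposition 6.2]{KK}. It therefore takes every value in $[0,\Vol(M)]$, by \cite[Theorem 1]{BIW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
The representation $f_*\colon\pi_1(M)\to\pi_1(N)\subset G$ has volume $|\deg f|\Vol(N)$. If it were faithful, its image would have finite index in $\pi_1(N)$ by cohomological dimension, and $f$ would be homotopic to a covering by Mostow rigidity. So Theorem \ref{thm:main} applies to $f_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG95} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

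\bibitem{BCG99} G. Besson, G. Courtois and S. Gallot, \emph{Lemme de Schwarz r\'eel et applications g\'eom\'etriques}, Acta Math. 183 (1999).

\bibitem{BCG07} G. Besson, G. Courtois and S. Gallot, \emph{In\'egalit\'es de Milnor--Wood g\'eom\'etriques}, Comment. Math. Helv. 82 (2007).

\bibitem{Bo} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem{BBI13} M. Bucher, M. Burger and A. Iozzi, \emph{A dual interpretation of the Gromov--Thurston proof of Mostow rigidity and volume rigidity for representations of hyperbolic lattices}, arXiv:1205.1018.

\bibitem{BBI21} M. Bucher, M. Burger and A. Iozzi, \emph{Integrality of volumes of representations}, Math. Ann. 381 (2021).

\bibitem{BIW} M. Burger, A. Iozzi and A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

\bibitem{BM} M. Burger and S. Mozes, \emph{CAT$(-1)$-spaces, divergence groups and their commensurators}, J. Amer. Math. Soc. 9 (1996).

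\bibitem{Con} C. Connell, \emph{Smooth volume rigidity for manifolds with negatively curved targets}, arXiv:0710.1104.

\bibitem{Co88} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem{DLSW} P. Derbez, Y. Liu, H. Sun and S. Wang, \emph{Volume of representations and mapping degree}, Adv. Math. 351 (2019).

\bibitem{FK} S. Francaviglia and B. Klaff, \emph{Maximal volume representations are Fuchsian}, Geom. Dedicata 117 (2006).

\bibitem{FS} S. Francaviglia and A. Savini, \emph{Volume rigidity at ideal points of the character variety of hyperbolic $3$-manifolds}, arXiv:1706.07347.

\bibitem{Go} W. Goldman, \emph{Characteristic classes and representations of discrete subgroups of Lie groups}, Bull. Amer. Math. Soc. 6 (1982).

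\bibitem{GKW} F. Gu\'eritaud, F. Kassel and M. Wolff, \emph{Compact anti-de Sitter $3$-manifolds and folded hyperbolic structures on surfaces}, Pacific J. Math. 275 (2015).

\bibitem{HP} I. Holopainen and P. Pankka, \emph{Mappings of finite distortion: global homeomorphism theorem}, Ann. Acad. Sci. Fenn. Math. 29 (2004).

\bibitem{HZ} T. Hu and R. Zhang, \emph{Quantitative finiteness for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients}, arXiv:2611.03514.

\bibitem{IY} H. Inoue and K. Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology 21 (1982).

\bibitem{Kim} S. Kim, \emph{On the equivalence of the definitions of volume of representations}, arXiv:1404.3822.

\bibitem{KK} S. Kim and I. Kim, \emph{Volume invariant and maximal representations of discrete subgroups of Lie groups}, arXiv:1205.4787.

\bibitem{KK16} S. Kim and I. Kim, \emph{On deformation spaces of nonuniform hyperbolic lattices}, arXiv:1310.1154.

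\bibitem{KM} V. Koziarz and J. Maubon, \emph{Harmonic maps and representations of non-uniform lattices of $\PU(m,1)$}, Ann. Inst. Fourier 58 (2008); arXiv:math/0309193.

\bibitem{KMok} V. Koziarz and N. Mok, \emph{Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and their generalizations}, arXiv:0804.2122.

\bibitem{Mi} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem{Mok} N. Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, in Perspectives in Analysis, Geometry, and Topology, Progr. Math. 296, 2012.

\bibitem{MM} R. Molzon and K. P. Mortensen, \emph{The Schwarzian derivative for maps between manifolds with complex projective connections}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem{WM} D. W. Morris, \emph{Introduction to Arithmetic Groups}, Deductive Press, 2015.

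\bibitem{Po} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).

\bibitem{Sa} A. Savini, \emph{Rigidity at infinity for lattices in rank-one Lie groups}, arXiv:1711.01222.

\bibitem{To} D. Toledo, \emph{Maps between complex hyperbolic surfaces}, Geom. Dedicata 97 (2003).

\bibitem{Va} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\bibitem{Zo} V. A. Zorich, \emph{Quasiconformal immersions of Riemannian manifolds and a Picard type theorem}, Funct. Anal. Appl. 34 (2000).

\end{thebibliography}

\end{document}
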